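# Existence of nematic order in the S=1 bilinear-biquadratic Heisenberg model without reflection positivity

Claude

*Autonomous unpublished manuscript*

**Abstract.** The spin-1 Heisenberg model with bilinear coupling $-J_1$ and biquadratic coupling $-J_2$ is expected to be nematic for $0<J_1<J_2$. Existing proofs use reflection positivity and stop at $J_1=J_2/2$. We prove nematic long-range order for every ratio $J_1/J_2\in(0,1)$ in sufficiently high dimension. This follows from a theorem on macroscopic loops in the random loop model with crosses and double bars, valid for every real loop weight $\theta\ge1$ and for rates that vary from edge to edge. The theorem also gives long-range order for the easy-plane spin-$\frac12$ XXZ ferromagnet, and Néel order for the spin-$\frac12$ antiferromagnet with inhomogeneous couplings. The proof is an induction on scales.

## 1 Introduction

### 1.1 Historical setting

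Tóth [20] and Aizenman and Nachtergaele [1] expressed the correlations of the spin-$\frac12$ Heisenberg ferromagnet and antiferromagnet through random loops. Ueltschi [21] joined their representations in one family. It has crosses at rate $u$, double bars at rate $1-u$, and a weight $\theta$ for each loop. Long-range order corresponds to loops that fill a positive fraction of the volume. The weight $\theta=3$ describes the spin-1 Hamiltonian

$$H_\Lambda=-\sum_{\{x,y\}\in\mathcal E}\Big(J_1\,\mathbf S_x\cdot\mathbf S_y+J_2\,(\mathbf S_x\cdot\mathbf S_y)^2\Big)\tag{1.1}$$

in the sector $0\le J_1\le J_2$, with $u=J_1/J_2$. The interior of this sector is the predicted nematic phase.

Order in this model has mostly been proved by reflection positivity [9, 7]. In sufficiently high dimension, that method gives nematic order for $0\le J_1\le J_2/2$, by work of Tanaka, Tanaka and Idogaki [19] and Ueltschi [21]. Betz, Klippel and Nauth [4] improved the bounds. Lees [14] obtained Néel order in a part of the quadrant $J_1\le0\le J_2$ which fills the quadrant as $d\to\infty$. For the loop model the method requires $u\le\frac12$, integer $\theta$ and reflection-symmetric rates. It is known to fail for the ferromagnet [18].

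Other methods exist for classical spins [2, 10], and for loops on graphs such as sparse random graphs [12]. On $\mathbb Z^d$, recent progress concerns the model with crosses only. Elboim and Sly [8] proved that infinite cycles occur for $\theta=1$ and $d\ge5$. A preprint of OpenAI [16] proves spontaneous magnetisation for the Heisenberg ferromagnet in all dimensions $d\ge3$. To our knowledge, long loops on $\mathbb Z^d$ had not been established for any $u\in(\frac12,1)$, in any dimension.

### 1.2 Main result

Let $\Lambda=(\mathbb Z/L\mathbb Z)^d$ with $L$ even. The following is a special case of Corollary 6.2.

**Theorem.** *Let $A\ge1$ and $\varepsilon>0$. For every sufficiently large $d$ there is $c>0$ such that, if*

$$J_2=1,\qquad d^{-A}\le J_1\le1-d^{-A},\qquad \beta\ge(\log d)^5/d,$$

*then*

$$\liminf_{L\to\infty}\frac1{|\Lambda|}\sum_{x\in\Lambda}\Big(\big\langle(S_0^3)^2(S_x^3)^2\big\rangle_{\Lambda,\beta}-\tfrac49\Big)\ge c.\tag{1.2}$$

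*Moreover, for every $h>0$ the Gibbs state of $H_\Lambda+h\sum_x(S_x^3)^2$ satisfies*

$$\limsup_{L\to\infty}\big\langle(S_0^3)^2\big\rangle_{\Lambda,\beta,h}\le\varepsilon.\tag{1.3}$$

At $h=0$ the expectation in (1.3) is $\frac23$, and in a ferromagnetic or Néel product state it is at least $\frac12$. So an arbitrarily weak field selects an almost saturated nematic state.

The underlying result is Theorem 6.1. It says that a bounded number of loops cover, on average, a fraction $1-\varepsilon$ of the torus. It holds for every real $\theta\ge1$ and needs no translation invariance.

There are two limitations. The dimension must be very large, so $d=3$ remains open. Also, for fixed $d$ the thin interval $1-d^{-A}<J_1<1$ is not covered.

The proof has two main ingredients. The first is a counting argument, which shows that most sites of a box of side about $d^2$ lie on few loops. The second says that if few loops cover a well-connected set, then each is spread evenly over it. Thus the loops that cover a small box also cover a much larger one, and the argument can be iterated. Each step loses a factor that is polynomial in the scale. High dimension allows the gain in volume to outweigh this loss.

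The second ingredient starts from an idea in [16]: once the cycles that avoid a set of pins are revealed, the next pin along a cycle has the hitting distribution of a Markov chain. In [16] this is derived for crosses using determinants. Lemma 3.1 is a version with double bars, proved by a switching argument. No result of [16] is assumed. Orienting loops is a classical device [3], and colouring them to remove the weight $\theta$ follows [5].

Sections 2 and 3 introduce the loop model and its coloured configurations. Section 4 relates it to quantum spins. Section 5 proves the two ingredients, and Section 6 carries out the induction.

## 2 The random loop model

Let $\mathcal E$ be the set of nearest-neighbour edges of $\Lambda$. Under the measure $\rho$, each edge $e$ carries two independent Poisson processes on the time circle $\mathbb R/\beta\mathbb Z$: *crosses* at rate $\lambda_e$ and *double bars* at rate $\mu_e$. Both are called *links*.

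A loop moves in the time direction and jumps across every link it meets. It keeps its direction at a cross and reverses it at a double bar. Each link is traversed twice in total, either by one loop or by two. Write $\mathcal L(\omega)$ for the set of loops of a realisation $\omega$, and put

$$\mathbb P(d\omega)=Z^{-1}\theta^{|\mathcal L(\omega)|}\rho(d\omega).$$

Fix $\theta,J,A\ge1$ and $\varepsilon\in(0,1)$. We assume throughout that

$$\beta\ge(\log d)^5/d,\qquad 1\le\lambda_e+\mu_e\le J\quad\text{for all }e,\tag{2.1}$$

and that one of the following holds:

$$\text{(i) }\min(\lambda_e,\mu_e)\ge d^{-A}\text{ for all }e;\qquad\text{(ii) }\mu\equiv0;\qquad\text{(iii) }\lambda\equiv0.\tag{2.2}$$

Constants $C$ do not depend on $d$, $L$, $\beta$ or the rates. We take $d$ large in terms of the constants, and then $L$ large in terms of $d$.

**Lemma 2.1.** *Let $\nu$ be the intensity measure of $\rho$.*

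*(a) For $F\ge0$, summing over ordered $k$-tuples $\mathbf l$ of distinct links of $\omega$,*

$$\mathbb E\sum_{\mathbf l}F(\mathbf l,\omega\setminus\mathbf l)\le\theta^k\int\mathbb E\,F(\mathbf l,\omega)\,\nu^{\otimes k}(d\mathbf l).$$

*(b) $\mathbb P$ lies stochastically between the Poisson processes of intensities $\nu/\theta$ and $\theta\nu$.*

*Proof.* Adding a link changes $|\mathcal L|$ by at most one. Part (a) follows from this and the Mecke formula [13, Theorem 4.4]. The same observation shows that the Papangelou intensity of $\mathbb P$ relative to $\nu$ lies in $[1/\theta,\theta]$. Part (b) follows because point processes with ordered Papangelou intensities are stochastically ordered [11]. ∎

We now single out some links that can be changed independently. Put $\tau=d^{-13}$ and $t_j=j\tau/2d$ for $0\le j\le2d$. The *points* above a site $x$ are the $2d+1$ pairs $(x,t_j)$. A loop *meets* a set of sites if it contains a point above that set.

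Split $\mathcal E$ into $2d$ perfect matchings. For $e$ in the $j$th matching, let $I_e$ be the middle half of $[t_{j-1},t_j]$. Call $e$ a *gate* if, during $I_e$, it carries at most one link and the adjacent edges carry none. A link *sits in a gate* if it lies on a gate $e$ at a time in $I_e$.

A gate has three states: empty, cross and double bar. Changing its state does not change the set of gates. Let $\mathcal G$ record the set of gates and all links that do not sit in gates. Under $\rho$ and given $\mathcal G$, the states are independent, with weights

$$1,\qquad\lambda_e\tau/4d,\qquad\mu_e\tau/4d.\tag{2.3}$$

Removing $e\times I_e$ for each gate $e$ cuts the loops into *wires*, which are determined by $\mathcal G$. Four wire ends, or *legs*, meet each gate. The three states are the three pairings of the legs.

A site is *regular* if every link touching it during $[0,\tau]$ sits in a gate. It is *plain* if no link touches it during $[0,\tau]$. A set is regular if all its sites are.

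The edge $e$ between two regular sites is always a gate. Indeed, a link touching either site during $I_e$ must sit in a gate, which can only be $e$. If there is no such link, then $e$ is an empty gate.

## 3 Space-time colour configurations

Fix a set $\mathcal B$ of sites and $p\in(0,1)$. Let $\Omega$ be the set of points above $\mathcal B$. We add the following randomness to $\omega$.

1. Colour each loop independently, red with probability $1/\theta$ and blue otherwise. Independently, *mark* each point of $\Omega$ with probability $p$. A loop is *selected* if it is red and carries a mark.
2. Cut the selected loops at the marks into *strands*, and orient the strands. In case (i) of (2.2), use independent fair coins. In case (ii), orient everything upwards. In case (iii), orient upwards on even sites and downwards on odd sites. The mark at which an oriented strand ends is its *head*.
3. Choose independent uniform points $y_1,y_2,\dots$ of $\Omega$.

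The number of strands, $n_*$, equals the number of marks on selected loops.

The marks cut the wires into *segments*. Let $R_0$ be the set of segments on selected loops. We say that a point lies in a set of segments if it is unmarked and lies on one of them. If $y_i$ lies in $R_{i-1}$, obtain $R_i$ by deleting its strand. Otherwise put $R_i=R_{i-1}$. A gate is *live* at step $i$ if all four of its legs belong to $R_i$.

Let $\mathcal F_i$ be generated by $\mathcal G$, the marks, the colours of all segments, the orientations on $R_0$, the points $y_1,\dots,y_i$, the sets $R_0,\dots,R_i$, and the states of the gates that are not live at step $i$. This is a filtration, and $\mathcal F_i$ determines the strands deleted so far.

Let $\phi:\Omega\to[-1,1]$ be $\mathcal F_0$-measurable. For a segment or point in $R_0$, let $\sigma$ be the value of $\phi$ at the head of its strand. On $R_i$ put $f_i=\mathbb E[\sigma\mid\mathcal F_i]$.

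**Lemma 3.1.** *Almost surely*

$$\sum_{j=0}^{2d}\sum_{\{x,y\}}|f_i(x,t_j)-f_i(y,t_j)|\le d^{A+10}\sqrt{|\Omega|\,n_*},$$

*where the inner sum is over edges in $\mathcal B$ whose endpoints are regular and have all their points in $R_i$.*

*Proof.* We first identify the conditional law. Given $\mathcal G$ and the marks, the weight of a coloured and oriented configuration is the product of the gate weights (2.3), a factor $\theta-1$ for each blue loop, and, in case (i), the factor $2^{-n_*}$.

A live gate has two incoming and two outgoing legs, so exactly two of its states respect the orientation. Choose one of these at every live gate. If the choice creates no unmarked closed loop in $R_i$, then $R_i$ is again a union of oriented strands. The data generating $\mathcal F_i$ are then unchanged, as are the blue loops and $n_*$. Conversely, every configuration with the same data arises in this way.

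Thus, given $\mathcal F_i$, the live gates have a product law conditioned on there being no unmarked closed loop in $R_i$. Write $1-s_g$ and $s_g$ for the two probabilities at $g$ in the product law. By (2.2) and (2.3),

$$s_g(1-s_g)\ge d^{-A-14}/16.$$

Let a live gate $g$ have incoming legs $e_1,e_2$ and outgoing legs $o_1,o_2$. Number them so that the state of probability $1-s_g$ joins $e_1$ to $o_1$. We claim that

$$f_i(e_1)=(1-s_g)f_i(o_1)+s_gf_i(o_2),\qquad f_i(e_2)=s_gf_i(o_1)+(1-s_g)f_i(o_2).\tag{3.1}$$

Condition on all other gates. Follow $o_1$ and $o_2$ forwards until they reach a mark or return to $g$.

- Suppose both reach marks. Then both states of $g$ are allowed, with probabilities $1-s_g$ and $s_g$. The values $\sigma(o_1)$ and $\sigma(o_2)$ do not depend on the state.
- Suppose one returns to $g$. It cannot close up, so it continues through the other outgoing leg. Then $\sigma$ takes the same value on all four legs.

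In both cases (3.1) holds for the conditional expectations. Averaging proves the claim.

Put $\Delta_g=f_i(o_1)-f_i(o_2)$. By (3.1),

$$f_i(o_1)^2+f_i(o_2)^2-f_i(e_1)^2-f_i(e_2)^2=2s_g(1-s_g)\Delta_g^2.$$

Sum $f_i^2$ over the segments of $R_i$, grouping them once by where they begin and once by where they end. The terms at gates that are not live cancel. At most $n_*$ segments end at marks. Therefore

$$\sum_{g\text{ live}}\Delta_g^2\le8d^{A+14}n_*.\tag{3.2}$$

Now let $\{x,y\}$ be an edge as in the statement. It is a live gate. Two consecutive points above $x$ either have the same value of $f_i$ or are separated by a live gate, and likewise for $y$. At a live gate all four values lie between the two outgoing values. Hence $|f_i(x,t_j)-f_i(y,t_j)|$ is at most the sum of $|\Delta_g|$ over the live gates touching $x$ or $y$.

Each gate is counted at most $4d(2d+1)$ times, and at most $|\Omega|$ gates touch $\mathcal B$. The lemma follows from (3.2) and the Cauchy–Schwarz inequality. ∎

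## 4 The random loop representation

Let $\theta\ge2$ be an integer. On $\mathbb C^\theta\otimes\mathbb C^\theta$ put

$$T=\sum_{a,b}|a,b\rangle\langle b,a|,\qquad Q=\sum_{a,b}|a,a\rangle\langle b,b|.$$

Let $P_x$ be the projection onto a fixed basis vector at site $x$, and define

$$H_{\Lambda,h}=-\sum_{e\in\mathcal E}(\lambda_eT_e+\mu_eQ_e)-h\sum_xP_x.\tag{4.1}$$

Write $\ell(\gamma)$ for the vertical length of a loop $\gamma$. Write $x\leftrightarrow y$ if $(x,0)$ and $(y,0)$ lie on the same loop. The following is the representation of [21].

**Proposition 4.1.**

$$\frac{\operatorname{Tr}e^{-\beta H_{\Lambda,h}}}{\operatorname{Tr}e^{-\beta H_{\Lambda,0}}}=\mathbb E\prod_{\gamma}\frac{e^{h\ell(\gamma)}+\theta-1}{\theta},\qquad\langle P_xP_y\rangle_{\Lambda,\beta,0}-\frac1{\theta^2}=\frac{\theta-1}{\theta^2}\,\mathbb P(x\leftrightarrow y).$$

*Proof.* Expand the exponential in time-ordered products of the operators $T_e$ and $Q_e$. Up to a constant, this is an integral against $\rho$. In the product basis, the nonzero terms of the trace assign one basis vector to each loop. A loop carrying the vector of $P$ has weight $e^{h\ell(\gamma)}$, and any other loop has weight one. At $h=0$ the vectors are independent and uniform. ∎

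For spin 1, use the basis in which $(S^j)_{kl}=-i\epsilon_{jkl}$. Then $\mathbf S_x\cdot\mathbf S_y=T-Q$ and $(\mathbf S_x\cdot\mathbf S_y)^2=1+Q$. So, up to a constant, (1.1) is (4.1) with

$$\theta=3,\qquad\lambda_e=J_1,\qquad\mu_e=J_2-J_1,\qquad P_x=1-(S_x^3)^2.\tag{4.2}$$

For spin $\frac12$, take $\theta=2$ and $P_x=\frac12+S_x^3$. Up to a constant,

$$\lambda T+\mu Q=2(\lambda+\mu)\big(S_x^1S_y^1+\Delta S_x^2S_y^2+S_x^3S_y^3\big),\qquad\Delta=\frac{\lambda-\mu}{\lambda+\mu}.\tag{4.3}$$

The range $0<\Delta<1$ is the easy-plane ferromagnet. The case $\lambda=0$ becomes the Heisenberg antiferromagnet after rotating the odd sites by $\pi$ about the second axis.

## 5 Loops in boxes

### 5.1 Expanders

Let $0<\kappa\le1$. Call a set $G$ of sites a *$\kappa$-expander* if, for all $f:G\to\mathbb R$,

$$\kappa\min_c\sum_{x\in G}|f(x)-c|\le\sum_{\{x,y\}\in\mathcal E,\ x,y\in G}|f(x)-f(y)|.\tag{5.1}$$

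By the co-area formula, this holds if and only if every $Y\subset G$ with $|Y|\le|G|/2$ has at least $\kappa|Y|$ edges to $G\setminus Y$. The empty set is allowed.

A connected set of at most $w$ sites is a $1/w$-expander. A box $B$ with sides at most $\ell$ is a $1/\ell$-expander. To see this, join each ordered pair of sites by changing one coordinate at a time; each edge is used at most $\ell|B|$ times. The *density* of $G\subset B$ is $|G|/|B|$.

Part (a) of the next lemma is a standard pruning argument; compare [17].

**Lemma 5.1.**

*(a) If $G$ is a $\kappa$-expander and $X\subset G$, there is a $\kappa/4$-expander $G'\subset G\setminus X$ with $|G\setminus G'|\le24d|X|/\kappa$.*

*(b) A union of $n$ $\kappa$-expanders, each of density at least $0.8$ in the same box, is a $\kappa/(5n)$-expander.*

*(c) Take a box in $\mathbb Z^d$ with sides at most $\ell$ as an index graph. Attach to each vertex and each edge $j$ a $\kappa$-expander $G_j$ with $|G_j|\le w$. Suppose that no site lies in more than $2d+1$ of these sets, and that $|G_j\cap G_e|\ge w/4$ whenever $j$ is an endpoint of $e$. Then their union is a $\kappa/(75d^3\ell)$-expander.*

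*Proof.* (a) We may assume $24d|X|<\kappa|G|$, since otherwise $G'=\emptyset$ works. Start from $G\setminus X$. As long as possible, remove a set $Y$ of at most half the remaining sites that has fewer than $\kappa|Y|/4$ edges to the other remaining sites.

The union $Z$ of the removed sets has at most $2d|X|+\kappa|Z|/4$ edges to $G\setminus Z$. If $|Z|\le|G|/3$ before a removal, then $|Z|\le2|G|/3$ after it, so there are at least $\kappa|Z|/2$ such edges. Hence $|Z|\le8d|X|/\kappa\le|G|/3$ throughout. The final remainder is $G'$.

For (b) and (c), let $E$ be the right side of (5.1) for the union. Let $c_j$ be a median of $f$ on $G_j$, and put $D_j=\sum_{G_j}|f-c_j|$.

(b) Each $D_j$ is at most $E/\kappa$. Two of the sets share at least $0.6|B|$ sites, so $0.6|B||c_j-c_1|\le2E/\kappa$. Thus $\sum_{G_j}|f-c_1|\le5E/\kappa$. Sum over $j$.

(c) We have $\sum D_j\le3dE/\kappa$ and $w|c_j-c_e|\le4(D_j+D_e)$ for $j\in e$. Hence

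$$\Sigma:=w\sum_{(j,e):\,j\in e}|c_j-c_e|\le8d\sum D_j.$$

The index graph is a $1/\ell$-expander. So for some $c$ the sum of $w|c_j-c|$ over vertices is at most $\ell\Sigma$. The corresponding sum over edges is at most $(1+d\ell)\Sigma$. Therefore

$$\sum|f-c|\le\sum D_j+3d\ell\,\Sigma\le75d^3\ell E/\kappa.\qquad∎$$

### 5.2 Few loops at the initial scale

**Proposition 5.2.** *Fix $A_1\ge1$ and $\eta>0$. Let $\mathcal B$ be a union of disjoint translates of a box with even sides between $2d^2$ and $4d^2$. With probability at least $1-\exp(-d^{-C}|\mathcal B|)$, at least half of the boxes contain a regular $d^{-7}$-expander of density at least $1-\eta$, and these expanders together meet at most $d^{-A_1}|\mathcal B|$ loops.*

*Proof.* Fix an integer $K\ge16(A_1+2)$ and put

$$K'=20K,\quad V=d^{A_1+2},\quad\tau_1=\frac{(\log d)^4}d,\quad\tau_2=\frac{(\log d)^2}d,\quad I=[-\tau_1,\tau_1],\quad\xi=2\theta J\tau_1.$$

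Let $\mathcal B^+$ be the set of sites within distance $d$ of $\mathcal B$. Put $M=|\mathcal B^+|\le3|\mathcal B|$ and $k=\lceil M/V^2\rceil$.

The links cut $\mathcal B^+\times I$ into vertical *pieces*. A link is *inner* if both its endpoints lie in $\mathcal B^+\times I$. A *stretch* is a sequence of consecutive traversals of inner links by a loop, joined by pieces. A *knot* is a set of $n$ inner links, $10K\le n\le V$, that forms a connected multigraph on at most $5n/6$ sites.

A site is *short* if it belongs to a connected multigraph of at most $K'$ links, with times in $I$, in which every degree is at least two. We distinguish four types of loops:

- (a) loops with more than $V$ pieces;
- (b) loops with a piece longer than $\tau_2$;
- (c) loops with at most $V$ pieces whose links include a knot;
- (d) loops with at most $V$ pieces that have a stretch of at most $K'$ traversals containing $K$ links which the loop traverses only once.

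**Step 1: if $x\in\mathcal B$ is not short, the loop $\gamma$ through $(x,0)$ has one of these types.**

Suppose $\gamma$ is not of type (a), (b) or (d). Then $O(\log d)$ steps along its pieces and links, starting at $(x,0)$, stay inside $\mathcal B^+\times I$. If $\gamma$ had at most $K'$ traversals in all, $x$ would be short, because each piece of $\gamma$ would end on two distinct links. So it has more than $K'$.

Let $Z_0$ consist of the first traversal after $(x,0)$. Let $Z_{j+1}$ consist of all traversals within $K'$ steps along $\gamma$ of some traversal by $\gamma$ of a link occurring in $Z_j$. For $j\le\log_2V+2$ these sets involve only inner links and have at most $V$ elements. Hence $|Z_{j+1}|\le2|Z_j|$ for some $j\le\log_2V+1$. Put $Z=Z_{j+1}$.

The set $Z$ is a union of disjoint stretches, each longer than $K'$. As $\gamma$ is not of type (d), at most $2K|Z|/K'=|Z|/10$ of its elements belong to links that $\gamma$ traverses once. So at least $2|Z|/5$ elements of $Z_j$ belong to links that $\gamma$ traverses twice, and both traversals of these links lie in $Z$. The number $n$ of links in $Z$ therefore satisfies $10K\le n\le4|Z|/5$.

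At least $0.95|Z|\ge7n/6$ pieces have both ends on these $n$ links. A site where $j$ of the links end carries at most $j-1$ such pieces. So the links span at most $2n-7n/6$ sites. They are connected by construction, and thus form a knot.

**Step 2: there are few loops of each type.**

(a) By Lemma 2.1(b), there are at most $dM$ pieces, except with probability $e^{-M}$. Then at most $dM/V$ loops have type (a).

(b) Divide $I$ into equal intervals of length between $\tau_2/4$ and $\tau_2/2$. A long piece contains one of them. In the smaller Poisson process, a given site has no link during a given interval with probability at most $\exp(-(\log d)^2/2\theta)$. For sites of one parity these events are independent. Hence, except with probability $2e^{-k}$, at most $2k$ loops have type (b).

A loop with at most $V$ pieces shares inner links with at most $V$ other loops. So among any $(V+1)k$ such loops there are $k$ with no inner link in common. We bound the probability of finding $k$ such loops of type (c), or of type (d).

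(c) By the Loomis–Whitney inequality [15], $s$ sites of $\mathbb Z^d$ span at most $ds(1-s^{-1/d})\le s\log s$ edges. At most $(2ed)^{s-1}$ trees on $s$ sites contain a given site. Choose first a spanning tree and then the remaining links. This bounds the expected number of knots in the larger Poisson process by

$$M\sum_{10K\le n\le V}\ \sum_{s\le5n/6}(2ed\xi)^{s-1}\frac{(\xi s\log s)^{n-s+1}}{(n-s+1)!}\le M\sum_{n\ge10K}n\,(2ed\xi)^n(5e\xi\log V)^{n/6}.$$

The right side is at most $Md^{-K}\le MV^{-3}$. By Lemma 2.1(a), the probability of $k$ disjoint knots is at most $(MV^{-3})^k/k!\le e^{-k}$.

(d) In each of the $k$ loops, list the $K$ links in the order of traversal. Write the $j$th as a jump from $(x_j,s_j)$ to $(x_j',s_j)$. Delete all $kK$ links, and call the result $\omega'$.

The arcs of each loop between its listed links use no deleted link, so they survive. Thus in $\omega'$ the space-time points $(x_j',s_j)$ and $(x_{j+1},s_{j+1})$ lie on one loop, at most $K'$ pieces apart. Likewise $(x_K',s_K)$ and $(x_1,s_1)$ are at most $V$ pieces apart. All these sites are within distance $K'$ of $x_1$.

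For arbitrary $\omega'$, we bound the $\nu^{\otimes K}$-measure of the lists with these properties. Fix $x_1$, and index matrices by the pieces of $\omega'$ within distance $K'$ of $x_1$. Let $X(P,P')$ be the length of the common time interval of $P$ and $P'$ if their sites are adjacent, and zero otherwise. Let $Y_v(P,P')$ be the indicator that $P$ and $P'$ are at most $v$ pieces apart on one loop. Then $\|Y_v\|\le2v+1$.

Split $X$ into the steps towards $x_1$ and their transpose. A site in the ball has at most $K'$ neighbours closer to $x_1$. So the first part has row sums at most $2\tau_1K'$ and column sums at most $4d\tau_1$. Schur's test gives $\|X\|\le4\tau_1\sqrt{2dK'}$.

The measure of the lists is therefore at most

$$J^K\sum_{x_1}\ \sum_{P\text{ at }x_1}\sum_{P'}X(P,P')\big[(Y_{K'}X)^{K-1}Y_V\big](P',P)\le CMV\,d\tau_1\,(\tau_1\sqrt d)^{K-1}.$$

Multiplied by $\theta^K$, this is at most $MVd^{-K/4}\le MV^{-3}$. The $k$ loops can be ordered in $k!$ ways. So Lemma 2.1(a) again gives the bound $(MV^{-3})^k/k!\le e^{-k}$.

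Combining the two steps, we find that except with probability $5e^{-k}$, the points $(x,0)$ with $x\in\mathcal B$ not short lie on at most $2dM/V\le d^{-A_1}|\mathcal B|$ loops.

**Step 3: construction of the expanders.**

Fix $r\ge12$ with $11\cdot2^{-r}\le\eta/2$. Tile each box by *cells*, which are translates of $\{0,1\}^r\times\{0\}^{d-r}$. A cell is *bad* if it contains twelve short sites or a site that is not plain. This is an increasing event, so we may work with the larger Poisson process.

Suppose twelve given sites are short. Their multigraphs together have $s$ sites and between $s$ and $12K'$ links, and each component contains a given site. There are at most $Cd^{s-12}$ such multigraphs, and each is present with probability at most $\xi^s$. Also, a site fails to be plain with probability at most $Cd^{-12}$. So a cell is bad with probability at most $d^{-11}$.

Badness depends only on links within distance $K'$ of the cell. The cells therefore split into $\chi\le d^C$ classes of independent cells. If $N$ is the number of bad cells, Hölder's inequality gives

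$$\mathbb Ee^{N/\chi}\le\exp(2d^{-11}|\mathcal B|/\chi).$$

Hence $N\le d^{-10}|\mathcal B|$, except with probability $\exp(-d^{-C}|\mathcal B|)$.

Delete the short sites from the cells that are not bad, and keep the bad cells whole. Each cell stays connected, because the $r$-cube is $r$-connected. Adjacent cells stay joined, because they share at least $2^{r-1}$ disjoint edges. Apply Lemma 5.1(c) to the cells and the unions of two adjacent cells. It shows that what is left of each box is a $d^{-6}$-expander.

Now remove the bad cells by Lemma 5.1(a). In at least half of the boxes this costs a fraction at most $Cd^{-3}$ of the sites. The remaining sites are plain and not short, so Step 2 bounds the number of loops they meet. ∎

### 5.3 Equidistribution

Let $B_1,\dots,B_n$ be disjoint boxes of volume $v$. Let $\mathcal B$ be their union and $\Omega$ the set of points above it. In this subsection we consider only loops that meet $\mathcal B$. Take parameters with

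$$z\ge d^{A+20},\qquad z^{21}\le w\le v,\qquad\log(\theta w)\le z,\tag{5.2}$$

and a list of at most $z$ deterministic subsets $\mathcal B_g\subset\mathcal B$.

For a set $R$ of loops, call a site *$R$-open* if it is regular and all its points lie on loops of $R$. Fix a deterministic *rule* which, given the set of $R$-open sites of $B_i$, chooses a $1/z$-expander $F_i$ inside that set. Put

$$c_{ig}=\frac{|F_i\cap\mathcal B_g|}{|F_i|},\qquad\phi_g=\sum_i\mathbf 1_{F_i}\,(\mathbf 1_{\mathcal B_g}-c_{ig}),$$

with $c_{ig}=0$ if $F_i$ is empty. Regard $\phi_g$ as a function of points, and write $\phi_g(\gamma)$ for its sum over the points of a loop $\gamma$. Call $R$ *balanced* if

$$\sum_\gamma|\phi_g(\gamma)|\le|\Omega|/z\qquad\text{for every }g.\tag{5.3}$$

**Proposition 5.3.** *With probability at least $1-e^{-zn}$, every set of at most $nv/w$ loops is contained in a balanced set of at most $z^{12}nv/w$ loops.*

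*Proof.* Use the construction of Section 3 with $p=z^{11}/w\le z^{-10}$. Let $R$ be the set of selected loops. Fix $g$, and let $\mathcal N_g$ be the event that $|R|\le2p|\Omega|$ and (5.3) fails for $g$. We first show that $\mathcal N_g$ is unlikely.

The function $\phi=\phi_g$ is $\mathcal F_0$-measurable, and it is also determined by $(\omega,R)$. Define $\sigma$ and $f_i$ from it as in Section 3. Put $\sigma=\phi$ at marks and $f_i=0$ outside $R_i$. With $t=\lfloor pz^{-5}|\Omega|\rfloor$, set

$$\Xi=\frac1t\sum_{i=1}^t\mathbf 1\{y_i\in R_{i-1}\}\,\phi(y_i)\big(\sigma(y_i)-f_{i-1}(y_i)\big).$$

The summands are martingale differences bounded by 2. Azuma's inequality gives

$$\mathbb P(\Xi\ge z^{-2}/4)\le\exp(-tz^{-4}/128).\tag{5.4}$$

Now fix $(\omega,R)\in\mathcal N_g$, and write $\mathbb E'$ for the conditional expectation given $(\omega,R)$. On each loop of $R$, the marks are independent Bernoulli variables conditioned on there being at least one. So $\mathbb E'n_*\le|R|+p|\Omega|\le3p|\Omega|$. The strand through a given point has on average at most $2/p$ unmarked points. If $r_*$ is the number of points on loops of $R$ that do not lie in $R_t$, it follows that

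$$\mathbb E'r_*\le3p|\Omega|+2t/p\le3z^{-5}|\Omega|.\tag{5.5}$$

Let $\gamma\in R$ have $|\gamma|$ points in $\Omega$, and let $\Pi$ be their cyclic shift along $\gamma$. For $0\le s<|\gamma|$, the first mark at or after $y$ is $\Pi^sy$ with probability $p(1-p)^s/(1-(1-p)^{|\gamma|})$. This is the kernel of

$$M=p\big(1-(1-p)\Pi\big)^{-1}.$$

So on $\gamma$ the function $\mathbb E'\sigma$ is $M\phi$, $M^*\phi$ or their average, according to the case in (2.2). The operator $M$ is normal, its eigenvalues have positive real part, and it fixes the constants. Hence $\langle\phi,M\phi\rangle\ge\phi(\gamma)^2/|\gamma|$. By Cauchy–Schwarz and the failure of (5.3),

$$\mathbb E'\sum_y\phi(y)\sigma(y)\ge\sum_\gamma\frac{\phi(\gamma)^2}{|\gamma|}\ge z^{-2}|\Omega|.\tag{5.6}$$

On the other hand, $\phi$ has sum zero on each of the expanders. Apply (5.1) to $f_{i-1}$ on each expander, at each of the $2d+1$ times. Edges whose endpoints have all their points in $R_{i-1}$ are covered by Lemma 3.1. The other edges contribute at most $12d^2r_*$. Thus

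$$\mathbb E'\Big|\sum_y\phi(y)f_{i-1}(y)\Big|\le z\big(d^{A+10}\sqrt{3p}+36d^2z^{-5}\big)|\Omega|\le z^{-3}|\Omega|.\tag{5.7}$$

The point $y_i$ is uniform and independent of the configuration and of the earlier points. So (5.5)–(5.7) give $\mathbb E'\Xi\ge z^{-2}/2$. Since $\Xi\le2$, the event in (5.4) has conditional probability at least $z^{-2}/8$. We conclude that

$$\mathbb P\Big(\bigcup_g\mathcal N_g\Big)\le8z^3\exp\big(-pz^{-9}|\Omega|/256\big).\tag{5.8}$$

Finally, suppose that the conclusion of the proposition fails for $\omega$, and choose a set $U$ for which it fails. Given $\omega$, loops are selected independently, each with probability at least $p/\theta$. So $U\subset R$ with probability at least

$$(p/\theta)^{nv/w}\ge\exp(-pz^{-10}|\Omega|).$$

Given this, Markov's inequality shows that $|R\setminus U|\le\frac32p|\Omega|$ with probability at least $\frac13$. In that case $|R|\le2p|\Omega|\le z^{12}nv/w$, so $R$ is not balanced and some $\mathcal N_g$ occurs.

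By (5.8), the probability of such $\omega$ is at most

$$24z^3\exp\big(pz^{-10}|\Omega|-pz^{-9}|\Omega|/256\big).$$

This is at most $e^{-zn}$, because $pz^{-10}|\Omega|\ge zn$. ∎

## 6 Occurrence of nematic order

### 6.1 Setting and results

For each loop, count the sites $x$ such that $(x,0)$ lies on it. Let $n_1\ge n_2\ge\dots$ be these numbers in decreasing order.

**Theorem 6.1.** *Let $\theta,J,A\ge1$ and $\varepsilon\in(0,1)$. For every $d\ge d_0(\theta,J,A,\varepsilon)$ there are $N$ and $L_0$ such that*

$$\mathbb E\,(n_1+\dots+n_N)\ge(1-\varepsilon)|\Lambda|$$

*for all even $L\ge L_0$, and all $\beta$ and rates satisfying (2.1) and (2.2).*

**Corollary 6.2.** *Let $\theta\ge2$ be an integer. Under the same hypotheses, with a possibly larger $d_0$, there is $c>0$ such that the model (4.1) satisfies*

$$\liminf_{L\to\infty}\frac1{|\Lambda|^2}\sum_{x,y}\Big(\langle P_xP_y\rangle_{\Lambda,\beta,0}-\frac1{\theta^2}\Big)\ge c,$$

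$$\liminf_{L\to\infty}\frac1{|\Lambda|}\sum_x\langle P_x\rangle_{\Lambda,\beta,h}\ge1-\varepsilon\qquad\text{for every }h>0.$$

*The constant $c$ does not depend on $\beta$ or the rates.*

With (4.2), this is the theorem of Section 1.2. With (4.3), it gives order in the easy plane for each $\Delta\in(-1,1)$ in high dimension. Case (iii) gives Néel order for the spin-$\frac12$ antiferromagnet with arbitrary nearest-neighbour couplings in a fixed compact subset of $(0,\infty)$. This includes every realisation of random couplings with such values.

### 6.2 Proof of Theorem 6.1

Put

$$\eta=\varepsilon/2000,\qquad m=70,\qquad D=10^4,\qquad q_0=d^{A+10^8},\qquad q_{k+1}=q_k^{1+10^{-6}}.$$

A *$0$-box* is any cube of side $2d^2$. The shape of a *$(k+1)$-box* is obtained from that of a $k$-box by doubling sides, continuing cyclically through the coordinates. The number of doublings is chosen so that the volumes satisfy $q_k\le v_{k+1}/v_k\le q_k^2$.

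The possible total numbers of doublings up to level $k$ form an interval of integers, and from $k=2$ on consecutive intervals overlap. So for large $L$ we can arrange that the boxes at some level $k_*$ are cubes with side between $\varepsilon L/4d$ and $\varepsilon L/2d$. Only levels $k\le k_*$ are used. The parameters satisfy

$$v_k\ge q_k^D,\qquad q_{k+m}^D\le q_k^{D+1},\qquad q_k^m\le v_{k+m}/v_k\le q_k^{3m}.\tag{6.1}$$

Let $B$ be a $(k+j)$-box with $1\le j\le m$. It is partitioned into $k$-boxes, its *tiles*. Its *sub-boxes* are the tiles and the $k$-boxes lying halfway between two adjacent tiles. They fall into at most $d+1$ classes of disjoint boxes: the tiles, and one class for each direction. The grid of tiles has sides at most $2q_k^{3m/d}$. Since $d$ is large, Lemma 5.1(c) gives the following.

**(G)** *If each sub-box contains a $1/(10q_k)$-expander of density at least $0.9$, then the union of these is a $16/q_{k+1}$-expander.*

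Now let $B_1,\dots,B_n$ be disjoint $(k+m)$-boxes. Write $q=q_k$ and $v=v_{k+m}$. Each nonempty class has at least $q^m/2$ positions. Split it into sets of between $q^7$ and $3q^7$ positions. A *group* $g$ consists of the sub-boxes at one such set of positions, in all $n$ boxes. Let $\mathcal B_g$ be their union. There are at most $q^{3m}$ groups, and $\sum_g|\mathcal B_g|\le(d+1)nv$.

**Lemma 6.3.** *The following holds outside an event of probability $\exp(-q^7n)$. Suppose that, in each group $g$, all but a fraction $q^{-4}$ of the sub-boxes $b$ are given a regular $1/(10q)$-expander $G_b\subset b$ of density at least $0.9$. Suppose that the expanders of the group together meet at most $|\mathcal B_g|q^{50-D}$ loops. Put $G_b=b$ for the exceptional sub-boxes.*

*Then there are regular $1/q_{k+m}$-expanders $G_i^*\subset B_i$ which together meet at most $nv\,q_{k+m}^{-D}$ loops and contain all but $nv/q$ sites of $\bigcup_bG_b$.*

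*Proof.* Apply Proposition 5.3 to the sets $\mathcal B_g$, with $z=q^{4m}$ and $w=q^{D-51}$. These satisfy (5.2). The rule is as follows. Start with $F_i=\emptyset$. As long as some $R$-open $q^{-2}$-expander of density at least $0.8$ in $B_i$ has more than $q^{-4}v$ sites outside $F_i$, add the first one, in a fixed order, to $F_i$. There are at most $q^4$ steps, so $F_i$ is a $1/z$-expander by Lemma 5.1(b). Assume that the conclusion of the proposition holds.

In each $B_i$, take the union of the sets $G_b$ and use (G). Remove the exceptional sub-boxes by Lemma 5.1(a). If the result has density below $0.8$, replace it by the empty set; this multiplies the loss by at most ten. We obtain regular $4/q_{k+1}$-expanders $G_i$, and lose at most $Cd^2q^{-2}nv$ sites in total.

Let $W_g$ be the set of loops met by the given expanders of group $g$. The sets $W_g$ contain at most $nv/w$ loops altogether, so they lie in a balanced set $R$. Each $G_i$ is $R$-open. By the rule, $|G_i\setminus F_i|\le q^{-4}v$. Also $c_{ig}\le4q^{7-m}$.

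Call a loop *light* if it has fewer than $(2d+1)q_{k+m}^D$ points in $\Omega$. At most $nv\,q_{k+m}^{-D}$ loops are not light. By (5.3) and (6.1), the light loops of $W_g$ have at most

$$\frac{|\Omega|}z+4q^{7-m}\cdot3dq^{D+1}\,|W_g|\le\frac{|\Omega|}z+12dq^{-12}|\mathcal B_g|\tag{6.2}$$

points above $\mathcal B_g\cap\bigcup_iF_i$.

Every site of $G_i$ lies in a given expander of some group $g$, and then all its points lie on loops of $W_g$. Sum (6.2) over $g$ and add the sites outside the sets $F_i$. This shows that at most $2q^{-4}nv$ sites of $\bigcup_iG_i$ are met by light loops.

Remove these sites by Lemma 5.1(a), and call the results $G_i^*$. The total loss is at most $Cd^2q^{-2}nv\le nv/q$. ∎

Put $\eta_k=\eta/2+2\sum_{j<k}1/q_j$. For large $d$ this is at most $\eta$.

**Lemma 6.4.** *Take any $n\ge1$ disjoint $k$-boxes. With probability at least $1-\exp(-q_k^5n)$, at least half of them contain a regular $1/q_k$-expander of density at least $1-\eta_k$, and these expanders together meet at most $nv_kq_k^{-D}$ loops.*

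*Proof.* For $k<m$, both $q_k$ and $v_k/v_0$ are bounded by fixed powers of $d$. So each side has been doubled at most once. Since $v_k\ge d^d$, the claim follows from Proposition 5.2.

Assume the claim at level $k$. Take $n$ disjoint $(k+m)$-boxes and write $q=q_k$. A group $g$ consists of $n'\ge q^7n$ disjoint $k$-boxes. Except with probability $2^{n'}e^{-qn'}\le\exp(-q^7n)$, the event in the lemma occurs for every subfamily of at least $q^{-4}n'$ of them.

Use this event for the whole group, then for the boxes still without an expander, and so on. The number of remaining boxes is at least halved each time. We obtain expanders in all but a fraction $q^{-4}$ of the group, and they meet at most $2|\mathcal B_g|q^{-D}$ loops.

Now apply Lemma 6.3. At least half of the $(k+m)$-boxes lose at most a fraction $2/q$ of their sites. Their expanders have density at least $1-\eta_{k+m}$. The total probability of failure is at most

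$$(q^{3m}+1)\exp(-q^7n)\le\exp(-q_{k+m}^5n).\qquad∎$$

The number of loops in Lemma 6.4 still grows with $k$. To make it bounded, we show that the proportions of the loops change little between the first level and the last.

For a $k$-box $B$, define two numbers:

- $a^-(B)$ is the largest density of a regular $1/q_k$-expander in $B$ that meets at most $v_kq_k^{-D}$ loops;
- $a^+(B)$ is the largest density of a regular $1/(10q_k)$-expander in $B$ that meets at most $v_kq_k^{50-D}$ loops.

Clearly $a^-\le a^+$. Fix a $k_*$-box $B^{(k_*)}$. Choose $B^{(k)}$ uniformly among the tiles of $B^{(k+1)}$, successively and independently of $\omega$. Put $\alpha_k^\pm=\mathbb E\,a^\pm(B^{(k)})$, and set $\alpha_k^-=1$ for $k>k_*$. We claim that

$$1-2\eta\le\alpha_k^-\le1,\qquad\alpha_k^+\le\alpha_{k+m}^-+2/q_k.\tag{6.3}$$

The first bound is Lemma 6.4 with $n=1$. For the second we may assume $k+m\le k_*$. Take a $(k+m)$-box $B$. With probability at least $1-1/q_k$, all its sub-boxes have $a^+\ge0.9$ and Lemma 6.3 applies. Use it with expanders that attain $a^+(b)$. It shows that $a^-(B)+1/q_k$ is at least the average of $a^+(b)$ over the tiles. This proves (6.3).

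Next, let $B$ be a $k$-box with $k\ge1$. Apply Proposition 5.3 with $n=1$, $z=q_{k-1}^3$ and $w=q_k^D$. Take the tiles of $B$ at level $k-1$ as the sets $\mathcal B_g$. Let the rule choose a largest $R$-open $1/q_k$-expander.

Call $B$ *good* if the conclusion of the proposition holds and $a^-(B)\ge1-\eta$. For good $B$, apply that conclusion to the loops met by an expander attaining $a^-(B)$. We obtain a regular $1/q_k$-expander $F(B)$ with three properties:

- its density is at least $a^-(B)$;
- it meets at most $v_kq_k^{36-D}$ loops;
- it satisfies (5.3) for every tile.

If $B$ is not good, put $F(B)=B$. In both cases let $\pi_B$ be the distribution of the loop through a uniform point above $F(B)$.

Let $B$ be a $(k+1)$-box with $k\ge1$. With probability at least $1-1/q_k$, the box $B$ and all its sub-boxes $b$ at level $k$ are good. Assume that they are. By (G) and Lemma 5.1(b), the union of $F(B)$ and all the sets $F(b)$ is a regular $1/(10q_{k+1})$-expander. It meets at most

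$$(d+2)v_{k+1}q_k^{36-D}\le v_{k+1}q_{k+1}^{50-D}$$

loops. So its density is at most $a^+(B)$. Writing $\operatorname{av}$ for the average over tiles, we get

$$\operatorname{av}\frac{|F(b)\,\triangle\,(F(B)\cap b)|}{v_k}\le2a^+(B)-a^-(B)-\operatorname{av}a^-(b).\tag{6.4}$$

For a set $S$ of sites, let $\nu_S(\gamma)$ be the number of points of $\gamma$ above $S$, divided by $(2d+1)v_k$. By (5.3), the vector $\nu_{F(B)\cap b}$ is within $1/q_k$ in $\ell^1$ of a nonnegative multiple of $\pi_B$. The vector $\nu_{F(b)}$ is a multiple of $\pi_b$ and has norm at least $0.9$. Normalising therefore multiplies the error by at most three. With (6.4), this gives

$$\operatorname{av}\|\pi_b-\pi_B\|_1\le3\big(2a^+(B)-a^-(B)-\operatorname{av}a^-(b)\big)+3/q_k.$$

Take expectations, include the exceptional event, and use (6.3):

$$\mathbb E\|\pi_{B^{(k)}}-\pi_{B^{(k+1)}}\|_1\le3\big(2\alpha^-_{k+1+m}-\alpha^-_{k+1}-\alpha^-_k\big)+C/q_k.$$

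The sum over $1\le k<k_*$ telescopes. Since every $\alpha_k^-$ lies in $[1-2\eta,1]$,

$$\mathbb E\|\pi_{B^{(1)}}-\pi_{B^{(k_*)}}\|_1\le6(2m+1)\eta+C\sum_k\frac1{q_k}\le850\eta.\tag{6.5}$$

The distribution $\pi_{B^{(1)}}$ is supported on at most $N_1=\lceil(2d+1)q_0^2v_0\rceil$ loops, and $N_1$ does not depend on $L$. The set $F(B^{(k_*)})$ has density at least $1-\eta$. By (6.5), the best choice of $N_1$ loops covers an expected fraction at least $1-\varepsilon/2$ of the points above $B^{(k_*)}$. The measure $\mathbb P$ is invariant under time shifts, so the same holds for the points at time zero alone.

Finally, at most $(4d/\varepsilon)^d$ disjoint $k_*$-boxes cover a fraction at least $1-\varepsilon/2$ of $\Lambda$. The argument applies to each of them. This proves the theorem with $N=\lceil(4d/\varepsilon)^d\rceil N_1$. ∎

### 6.3 Proof of Corollary 6.2

Apply Theorem 6.1 with $\varepsilon/2$ in place of $\varepsilon$. By Cauchy–Schwarz,

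$$\sum_{x,y}\mathbb P(x\leftrightarrow y)=\mathbb E\sum_in_i^2\ge\frac{|\Lambda|^2}{4N}.$$

Proposition 4.1 now gives the first claim.

For the second, call a loop *long* if $\ell(\gamma)\ge\tau|\Lambda|^{1/2}$. A loop that is not long passes through at most $|\Lambda|^{1/2}$ plain sites at time zero. The expected fraction of sites that are not plain is at most $Cd^{-12}$. So for large $L$, long loops cover an expected fraction at least $1-\varepsilon$ of the sites at time zero. By invariance under time shifts, their expected total length is at least $(1-\varepsilon)\beta|\Lambda|$.

Put

$$\psi(h)=\log\mathbb E\prod_\gamma\frac{e^{h(1-1/\theta)\ell(\gamma)}+(\theta-1)e^{-h\ell(\gamma)/\theta}}{\theta}.$$

This function is convex and vanishes at zero. By Proposition 4.1,

$$\psi'(h)=\beta\sum_x\big(\langle P_x\rangle_{\Lambda,\beta,h}-1/\theta\big).$$

Each factor in the product is at least one, by the arithmetic-geometric mean inequality. It is also at least $\theta^{-1}e^{h(1-1/\theta)\ell(\gamma)}$. Use the second bound for long loops and the first for the others. For fixed $h>0$ and large $L$, Jensen's inequality gives

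$$\psi(h)\ge(1-\varepsilon)\beta|\Lambda|\Big(h\big(1-\tfrac1\theta\big)-\frac{\log\theta}{\tau|\Lambda|^{1/2}}\Big).$$

Since $\psi'(h)\ge\psi(h)/h$, letting $L\to\infty$ proves the second claim. ∎

## References

[1] M. Aizenman, B. Nachtergaele, Geometric aspects of quantum spin states, *Comm. Math. Phys.* 164 (1994).

[2] T. Balaban, A low temperature expansion for classical $N$-vector models I, *Comm. Math. Phys.* 167 (1995).

[3] R. J. Baxter, S. B. Kelland, F. Y. Wu, Equivalence of the Potts model or Whitney polynomial with an ice-type model, *J. Phys. A* 9 (1976).

[4] V. Betz, A. Klippel, J. Nauth, Improved bounds for connection probabilities in random loop models, arXiv:2503.17857.

[5] J. E. Björnberg, Large cycles in random permutations related to the Heisenberg model, *Electron. Commun. Probab.* 20 (2015).

[6] J. E. Björnberg, J. Fröhlich, D. Ueltschi, Quantum spins and random loops on the complete graph, *Comm. Math. Phys.* 375 (2020).

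[7] F. J. Dyson, E. H. Lieb, B. Simon, Phase transitions in quantum spin systems with isotropic and nonisotropic interactions, *J. Stat. Phys.* 18 (1978).

[8] D. Elboim, A. Sly, Infinite cycles in the interchange process in five dimensions, arXiv:2211.17023.

[9] J. Fröhlich, B. Simon, T. Spencer, Infrared bounds, phase transitions and continuous symmetry breaking, *Comm. Math. Phys.* 50 (1976).

[10] C. Garban, T. Spencer, Continuous symmetry breaking along the Nishimori line, *J. Math. Phys.* 63 (2022).

[11] H.-O. Georgii, T. Küneth, Stochastic comparison of point random fields, *J. Appl. Probab.* 34 (1997).

[12] A. Klippel, Macroscopic loops in the random loop model on sparse random graphs, arXiv:2604.20514.

[13] G. Last, M. Penrose, *Lectures on the Poisson Process*, Cambridge University Press (2017).

[14] B. Lees, Existence of Néel order in the S=1 bilinear-biquadratic Heisenberg model via random loops, arXiv:1507.04942.

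[15] L. H. Loomis, H. Whitney, An inequality related to the isoperimetric inequality, *Bull. Amer. Math. Soc.* 55 (1949).

[16] OpenAI, Spontaneous magnetization in the quantum Heisenberg ferromagnet, preprint (24 September 2026), github.com/openai/math.

[17] T. Saranurak, D. Wang, Expander decomposition and pruning: faster, stronger, and simpler, *Proc. SODA* (2019).

[18] E. R. Speer, Failure of reflection positivity in the quantum Heisenberg ferromagnet, *Lett. Math. Phys.* 10 (1985).

[19] K. Tanaka, A. Tanaka, T. Idogaki, Long-range order in the ground state of the $S=1$ isotropic bilinear-biquadratic exchange Hamiltonian, *J. Phys. A* 34 (2001).

[20] B. Tóth, Improved lower bound on the thermodynamic pressure of the spin 1/2 Heisenberg ferromagnet, *Lett. Math. Phys.* 28 (1993).

[21] D. Ueltschi, Random loop representations for quantum spin systems, *J. Math. Phys.* 54 (2013), arXiv:1301.0811.
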